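# Absence of thermalization in a Fermi liquid beyond the kinetic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a sudden weak quench from the Fermi sea in the Hubbard model on the cubic lattice at low density. We prove, uniformly in the volume and with no assumption on perturbation theory, that the density of particles and holes at time $t$ is at most $U^2(1+Ut)^{2/3}$, up to a power of $\ln(1/U)$. In the Gibbs state of the same energy this density is at least of order $U$. Thermalization therefore takes a time of at least $U^{-5/2}$, up to logarithms, which is parametrically longer than the kinetic time $U^{-2}$. On shorter times the one-particle correlations keep their zero-temperature power law, in mean square, beyond the thermal length. We also show that the jump at the Fermi surface survives up to the kinetic time, again up to logarithms.

## I. Introduction

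Landau's theory [1] rests on the scarcity of collisions near the Fermi surface. A generic weakly interacting system relaxes in the kinetic time $U^{-2}$, but in a cold Fermi gas the Pauli principle should make relaxation much slower. An interaction quench tests this idea. It injects an energy density of order $U^2$, which corresponds to a temperature $T_*\sim U$. Once that temperature is established, the momentum distribution is rounded and correlations decay exponentially beyond the length $1/T_*$.

Moeckel and Kehrein [2] found at second order that the quench first produces a prethermal state with a sharp Fermi surface. From a Boltzmann equation they estimated its lifetime as $U^{-4}$. Dynamical mean-field theory [3], kinetic equations [4] and truncated equations of motion [5] have been used to explore this regime. Maraga, Silva and Fabrizio [6] computed the structure factor at second order in $U$, and the Fermi jump at second order in the scattering length. Both keep their zero-temperature singularities as $t\to\infty$. As those authors stress, this describes the true dynamics only if the limits of long time and weak coupling commute. Their calculation gives no controlled time interval at fixed $U$.

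Rigorous results have so far concerned other regimes. The prethermalization theorem of Ref. [7] requires an unperturbed Hamiltonian with equally spaced levels. Lieb–Robinson bounds compare the interacting and free dynamics with an error $Ut^4$ in three dimensions [8]. Cárdenas and Chen [9] obtain Boltzmann dynamics near the Fermi ball in a scaling different from the kinetic one. Madsen, Nam, Spohn and Tran [10] reach short kinetic times for equilibrium correlations at fixed temperature in dimension $d\ge4$. Lucas [11] proves slow umklapp relaxation of the total momentum in typical low-energy states. To our knowledge, no previous theorem excludes thermalization of the quenched Fermi sea on the kinetic time scale.

Here we exclude it on that scale and well beyond. Section II states the result. Section III dresses the fermions and treats the jump, and Section IV passes the kinetic time. Section V discusses what remains open. The technical estimates are proved in the appendices.

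Several tools are borrowed. The dressing is a first-order Schrieffer–Wolff transformation. Controlling excitations by the kinetic energy is standard [12]. Cubic operators are bounded through their anticommutator as in Ref. [13], and the commutator bound (B4) is a case of an idea of Kuwahara [14]. Estimate (C5) is a many-body analogue of velocity averaging [15].

## II. What thermalization requires after a weak quench

Take a periodic cubic lattice of $V$ sites, with
$$\xi_k=-2\sum_{i=1}^3\cos k_i-\mu,\qquad -6<\mu<-4 .$$
The Fermi sea $|0\rangle$ fills the levels $\xi_k\le0$ and has $\nu$ electrons per site and spin. Put $a_{k\sigma}=c_{k\sigma}$ for $\xi_k>0$ and $a_{k\sigma}=c^\dagger_{k\sigma}$ otherwise. The words creator, annihilator and normal order always refer to $a^\dagger$ and $a$. At fixed particle numbers the Hubbard Hamiltonian is, up to a constant, $\mathcal H=\mathcal H_0+U\mathcal U$ with
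$$\mathcal H_0=\sum_{k\sigma}|\xi_k|\,a^\dagger_{k\sigma}a_{k\sigma},\qquad \mathcal U=\sum_x(n_{x\uparrow}-\nu)(n_{x\downarrow}-\nu).\tag{1}$$
Both terms are normal ordered, so $\psi_t=e^{-i\mathcal Ht}|0\rangle$ has energy zero.

Throughout, $U>0$ is small and $V\ge V_0(U)$, with $V_0$ independent of time. We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $\mu$. We write $A\lessapprox B$ if a fixed power of $\ln(1/U)$ is also allowed. Spin indices are mostly omitted.

### A. An energy bound valid at all times

Divide the $\xi$ axis into *bands*. The two innermost, $(-U,0]$ and $(0,U]$, have *scale* $\Delta=U$. For $\Delta=2U,4U,\dots$, the two intervals $\Delta/2<|\xi|\le\Delta$ have scale $\Delta$. A band contains $\lesssim\Delta V$ levels.

A *field* is an operator
$$\varphi(x)=V^{-1/2}\sum_{k\in\text{band}}m(k)\,e^{ikx}c_{k\sigma},\qquad |m|\le1,$$
or its adjoint. Each field is either a creator or an annihilator, and we denote its scale by $\Delta_\varphi$. Splitting $c_x$ into bands writes $\mathcal U$ as a sum of $O(\ln^4(1/U))$ terms $\sum_xO(x)$. Each *monomial* $O(x)$ is a normal-ordered product of four fields, its *legs*. Two legs are of type $c$ and two of type $c^\dagger$.

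Consider a translation-invariant state with $\langle\mathcal H\rangle\le0$, and put $\kappa=\langle\mathcal H_0\rangle/V$. A band of scale $\Delta>U$ holds at most $2\kappa/\Delta$ excitations per site. In each monomial, move a leg of the largest scale $\Delta$ next to the bra or the ket, and bound the other legs by $\|\varphi\|\lesssim\Delta_\varphi^{1/2}$. Summing over the three lower scales gives $C\kappa^{1/2}\Delta$. The monomials with all scales equal to $U$ contribute $O(U^2)$. Hence $|\langle\mathcal U\rangle|/V\lesssim\kappa^{1/2}+U^2$, and $\langle\mathcal H\rangle\le0$ forces
$$\kappa\lesssim U^2.\tag{2}$$

We call a translation eigenvector $\psi$ *cold* if every band of scale $\Delta$ holds $\lesssim U^2/\Delta$ excitations per site. By (2), $\psi_t$ is cold for all $t$. In a cold state
$$\|\varphi\psi\|\lesssim\Delta_\varphi^{1/2}\,\frac{U}{\Delta_\varphi}\qquad\text{if $\varphi$ is an annihilator or }\Delta_\varphi\lesssim U.\tag{3}$$
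Thus an annihilator acting on the ket, or a creator acting on the bra, gains a factor $U/\Delta_\varphi$ over its norm.

### B. An observable that tells the two states apart

With $n_{k\sigma}(t)=\langle c^\dagger_{k\sigma}c_{k\sigma}\rangle_t$, the density of particles and holes is
$$\mathcal N(t)=\frac1V\sum_{k\sigma}\langle a^\dagger_{k\sigma}a_{k\sigma}\rangle_t=\frac1V\sum_{k\sigma}|n_{k\sigma}(t)-n_{k\sigma}(0)|.$$
Let $\mathcal N_*$ be its value in the canonical Gibbs state with the same particle numbers and mean energy as $\psi_t$. Equation (2) only gives $\mathcal N\lesssim U$, which is the thermal order of magnitude. The dynamics obeys a stronger bound.

**Theorem.** *For all sufficiently small $U$, all $V\ge V_0(U)$ and all $t\ge0$:*

*(a)* $\ \mathcal N(t)\lessapprox U^2(1+Ut)^{2/3}$.

*(b)* $\ |n_{k\sigma}(t)-n_{k\sigma}(0)|\lessapprox U^2(1+Ut)^2$ *for every $k$ with $|\xi_k|\le U$.*

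*(c)* $\ \mathcal N_*\gtrsim U$.

Part (c) is proved in Appendix A. Together, (a) and (c) show that the momentum distribution stays at an $L^1$ distance $\gtrsim U$ from the thermal one for
$$t\le U^{-5/2}/\ln^{p}(1/U),\tag{4}$$
where $p$ is a constant. At the kinetic time $t=U^{-2}$ one has $\mathcal N(t)/\mathcal N_*\lessapprox U^{1/3}$.

The theorem also controls $G(r,t)=\langle c^\dagger_{r\sigma}c_{0\sigma}\rangle_t$. By Parseval's identity,
$$\sum_r|G(r,t)-G(r,0)|^2\le\mathcal N(t).$$
As $V\to\infty$, the Friedel tail of the sea, of amplitude $r^{-2}$, has weight $\sum_{|r|>R}|G(r,0)|^2\asymp1/R$. This tail therefore survives, with small relative error in mean square, for all $R\ll1/\mathcal N(t)$. For times much shorter than (4), that range extends far beyond the thermal length $1/U$.

## III. Dressed fermions and the Fermi jump

Let $\Delta_+$ and $\Delta_-$ be the largest scales among the creators and among the annihilators of a monomial. Set either equal to $U$ if there is no such leg. The monomial is *balanced* if $1/8\le\Delta_+/\Delta_-\le8$. Write $\mathcal U=\mathcal U_b+\mathcal U_u$ for the balanced and unbalanced parts.

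An unbalanced monomial of top scale $\Delta$ changes $\mathcal H_0$ by an amount $\omega$ with $\Delta/4\le|\omega|\le4\Delta$. Dividing its momentum kernel by $\omega$ defines a real anti-Hermitian operator $S$ with $[\mathcal H_0,S]=\mathcal U_u$.

Let $O_s=e^{i\mathcal H_0s}Oe^{-i\mathcal H_0s}$. This is again a monomial, since only the multipliers $m$ change. Extend $1/\omega$ smoothly to a function supported in $|\omega|\le8\Delta$ and take its Fourier transform. The contribution of $O$ to $S$ then becomes
$$\int ds\,w(s)\sum_xO_s(x),\qquad \int|w|\,ds\lesssim1/\Delta.\tag{5}$$

For $\varphi$ linear in the fermions, define $\tilde\varphi=\varphi+U[\varphi,S]$. The Jacobi identity gives the exact equation
$$[\tilde\varphi,\mathcal H]=\widetilde{[\varphi,\mathcal H_0]}+R(\varphi),\qquad R(\varphi)=U[\varphi,\mathcal U_b]+U^2[[\varphi,S],\mathcal U].\tag{6}$$

**Lemma 1** (Appendix B). *Every field satisfies*
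$$\|[\varphi,\mathcal U_b]\|+\|[\varphi,S]\|+\|[[\varphi,S],\mathcal U]\|\lessapprox\Delta_\varphi^{1/2},\tag{7}$$
*and the same sum is $\lessapprox1$ for $\varphi=a_k$. Let $\psi$ be cold. For annihilation fields $\varphi_1,\dots,\varphi_n$ with $n\le4$,*
$$\|R(\varphi_1)\tilde\varphi_2\cdots\tilde\varphi_n\psi\|\lessapprox U^2\prod_i\Delta_{\varphi_i}^{1/2}.\tag{8}$$
*For $|\xi_k|\le U$ one has $\|R(a_k)\psi\|\lessapprox U^2$. For a band of scale $\Delta$,*
$$\Big|\,\mathrm{Im}\,\frac1V\sum_{k\in\rm band}\langle a_k^\dagger[[a_k,S],\mathcal U]\rangle\Big|\lessapprox U\Delta^{1/2}.\tag{9}$$

Part (b) of the theorem follows at once. Integrating (6) for $|\xi_k|\le U$ gives
$$\|\tilde a_k\psi_t\|\le\|\tilde a_k\psi_0\|+\int_0^t\|R(a_k)\psi_s\|\,ds\lessapprox U+U^2t,$$
and $\|\tilde a_k-a_k\|\lessapprox U$. In particular, the jump at the Fermi surface stays close to one until $t\sim U^{-2}$, up to logarithms.

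## IV. Beyond the kinetic time

To go further we must use the oscillation of the balanced terms.

Call a balanced monomial *low* if all its scales are at most $8U$. Any other balanced monomial has a creator and an annihilator whose scales are within a factor 8 of its top scale $\Delta_1$. We call them legs 1 and 4 and place them at the far left and the far right. The two *middle legs*, 2 and 3, have scales $\Delta_2\ge\Delta_3$. In a low monomial, legs 1 and 4 are simply the outer ones. Applying (3) at both ends gives
$$|\langle O\rangle|\lesssim U^2(\Delta_2\Delta_3)^{1/2}/\Delta_1.\tag{10}$$

A monomial is *diagonal* if its two $c$ legs lie in the same bands as its two $c^\dagger$ legs, counted with multiplicity and ignoring spin. A diagonal monomial conserves the number of excitations in every band. The other monomials become small when averaged over the free motion.

**Lemma 2** (Appendix C). *There is a constant $c_0\in(0,1)$ with the following property. Let $O$ be balanced and not diagonal, with $\Delta_1\le c_0$. For $U^{3/2}\le\eta\le U$, put $\overline O_\eta=\eta\int_0^{1/\eta}O_s\,ds$. In every cold state,*
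$$|\langle\overline O_\eta\rangle|\lessapprox U^2\Big(\frac{\eta}{\Delta_*}+\eta^{1/2}\Big),\tag{11}$$
*where $\Delta_*=\Delta_2$ if $\Delta_2\ge64\Delta_3$, and $\Delta_*=U$ otherwise.*

### A. From free averages to the true dynamics

**Proposition.** *If $O$ is balanced and not diagonal, then*
$$\Big|\int_0^t\langle O\rangle_{t'}\,dt'\Big|\lessapprox U+t\,U^2\Delta_3^{1/2}.\tag{12}$$

*Proof.* For $\Delta_1>c_0$ this follows from (10), so assume $\Delta_1\le c_0$. Let $\tilde O_s$ be $O_s$ with every leg dressed, and put $h(t,s)=\langle\psi_t|\tilde O_s|\psi_t\rangle$.

By (3) and (7), a dressed outer leg still gains a factor $\lessapprox U/\Delta_1$ when it acts on the state. Replace the legs by dressed ones one at a time, always keeping this gain at one end. This gives
$$|h(t,s)-\langle O_s\rangle_t|\lessapprox U^2(\Delta_2\Delta_3)^{1/2}.\tag{13}$$

By (6), $E=(\partial_t-\partial_s)h$ is a sum of four terms, each with one leg replaced by its remainder $R$. Suppose that leg is a creator. All legs to its left are then creators, and (8) bounds their joint action with $R$ on the bra. The legs to its right gain $U/\Delta_1$ on the ket; for a low monomial this factor is of order one. The case of an annihilator is the adjoint. Hence
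$$|E|\lessapprox U^3(\Delta_2\Delta_3)^{1/2}.\tag{14}$$

Choose $\eta=1/\tau=U\Delta_2^{1/2}$ and define $B(t)=\int_0^\tau(1-s/\tau)\,h(t,s)\,ds$. Integration by parts in $s$ gives
$$h(t,0)=\frac1\tau\int_0^\tau h\,ds-\frac{dB}{dt}+\int_0^\tau\Big(1-\frac s\tau\Big)E\,ds.\tag{15}$$
With this $\eta$, both cases of (11) are $\lessapprox U^2\Delta_3^{1/2}$. The error (13) and $\tau$ times (14) obey the same bound.

It remains to bound $B$. Up to an error $\lessapprox U$ coming from (13), it is the average of $\tau'\langle\overline O_{1/\tau'}\rangle$ over $0<\tau'<\tau$. For $\tau'\le1/U$ this quantity is $\lesssim U$ by (10). For $1/U<\tau'\le\tau\le U^{-3/2}$ it is $\lessapprox U+U^2\tau'^{1/2}\lesssim U$ by (11). Integrating (15) in time proves (12). ∎

### B. Counting the excitations

Fix a scale $\delta$ with $U\le\delta\lesssim1$. Let $F$ be the number operator for excitations in the bands of scale at most $\delta$. Put $f(t)=V^{-1}\sum\langle\tilde a_k^\dagger\tilde a_k\rangle_t$, where this sum and those below run over the same bands. By (6),
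$$\frac{df}{dt}=\frac{U}{V}\langle i[\mathcal U_b,F]\rangle+\frac{2U^2}{V}\,\mathrm{Im}\sum\langle a_k^\dagger[[a_k,S],\mathcal U]\rangle+\frac{2U}{V}\,\mathrm{Im}\sum\langle[a_k,S]^\dagger R(a_k)\rangle .$$

The second term is $\lessapprox U^3\delta^{1/2}$ by (9). The third is $\lessapprox U^3\delta$ by the Cauchy–Schwarz inequality, Parseval's identity, (7) and (8).

In the first term, the commutator multiplies each monomial by an integer between $-4$ and $4$. This integer vanishes unless the monomial is not diagonal and has a leg of scale at most $\delta$. In that case $\Delta_3\lesssim\delta$, and the Proposition applies.

Since $f(0)\lessapprox U^2$, we obtain $f(t)\lessapprox U^2+tU^3\delta^{1/2}$. By (7), the same bound holds for $\langle F\rangle_t/V$. The remaining bands hold $\lesssim U^2/\delta$ excitations per site, so
$$\mathcal N(t)\lessapprox U^2/\delta+t\,U^3\delta^{1/2}.$$
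Choosing $\delta\asymp(1+Ut)^{-2/3}$ proves part (a). If this value of $\delta$ is below $U$, part (a) already follows from $\mathcal N\lesssim U$. ∎

## V. Discussion

### A. Relation to the perturbative results

Reference [6] found, under an assumption on the order of limits, that zero-temperature correlations outlive a weak quench. For the one-particle correlations we have proved a finite-time form of this statement, at fixed coupling and in the thermodynamic limit. The proof uses no quasi-free approximation and no kinetic equation. The energy bound (2) is the only information about $\psi_t$ that enters the estimates.

### B. What remains open

The theorem says nothing about $t\to\infty$ at fixed $U$, or about the structure factor. The jump itself is controlled only up to the kinetic time.

We do not expect the exponent $5/2$ to be optimal. Heuristically, excitations of energy $\epsilon$ decay at the rate $U^2\epsilon^2$, so at time $t$ the injected energy sits at $\epsilon\sim(U^2t)^{-1/2}$. This suggests $\mathcal N\sim U^3t^{1/2}$ and reproduces the time $U^{-4}$ of Ref. [2]. Closing the gap between $U^{-5/2}$ and $U^{-4}$ is an open problem.

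## Appendix A: The thermal density of excitations

Let $\varrho$ be the uniform mixture of all plane-wave Slater determinants that have $\nu V$ electrons of each spin and agree with the sea outside $|\xi|\le bU$. Its entropy is $\gtrsim bUV$. It has $\langle\mathcal H_0\rangle\lesssim b^2U^2V$ and $\langle\mathcal U\rangle=0$.

The operator $A=[\mathcal H_0,\mathcal U]$ is anti-Hermitian, has finite range and conserves both particle numbers. In $\varrho$ one has $\langle[A,\mathcal H_0]\rangle=0$. In the sea,
$$\langle[A,\mathcal U]\rangle=-2\langle\mathcal U\mathcal H_0\mathcal U\rangle\le-cV .$$
By Wick's theorem, this value changes only by $O(bUV)$ in $\varrho$. Moreover $\|[A,[A,\mathcal H]]\|\lesssim V$. For $\theta>0$, the state $e^{-\theta A}\varrho e^{\theta A}$ therefore has energy per site at most
$$Cb^2U^2-c'\theta U+C\theta^2 .$$
This is negative for $\theta=c'U/2C$ and a small constant $b$.

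At infinite temperature the energy is positive, so the Gibbs state of energy zero has a positive temperature. It maximizes the entropy among states of energy at most zero. Its entropy per site thus satisfies $s_*\ge s_0U$, with a constant $s_0>0$.

Now apply the Gibbs variational principle to $\beta\mathcal H_0+z\sum a^\dagger a$, with $\beta=\beta_0/U$ and $z>0$. Together with (2) it gives
$$s_0U\le s_*\le C\beta_0U+z\,\mathcal N_*+Ce^{-z}U/\beta_0 .$$
Taking $\beta_0$ small and then $z$ large proves part (c). ∎

## Appendix B: Operator estimates

### 1. Separating the legs

Let $P$ be normal ordered and homogeneous of degree $n$. Add $n-1$ empty copies of each mode. An orthogonal rotation then produces $n$ independent species
$$a^{(i)}=n^{-1/2}a+(\text{added modes}).$$
Let $P'$ be $P$ with its $i$th leg assigned to species $i$. Projecting the added modes on their vacuum turns $P'$ into $n^{-n/2}P$. Hence $|\langle P\rangle|$, $\|P\psi\|$ and $\|P\|$ are bounded by a constant times the same quantities for $P'$. The enlarged state is cold if $\psi$ is, since each species has smaller occupations.

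We may therefore assume that the legs of a normal-ordered product belong to different species, so that they all anticommute. For a species of scale $\lesssim U$ we may then also exchange the names creator and annihilator, since the coldness bound holds either way.

### 2. Cubic operators

For three species, let $T=\sum t_{ijl}\,\alpha_i^\dagger\beta_j\gamma_l$. Removing one leg gives
$$Y_i=\sum_{jl}t_{ijl}\beta_j\gamma_l,\qquad W_j=\sum_{il}t_{ijl}\alpha_i^\dagger\gamma_l,\qquad Z_l=\sum_{ij}t_{ijl}\alpha_i^\dagger\beta_j .$$
One has $\{T,T^\dagger\}=\sum_iY_i^\dagger Y_i+\sum_{ii'}\alpha_{i'}^\dagger\alpha_i[Y_{i'},Y_i^\dagger]$, and
$$[\beta_j\gamma_l,\gamma_{l'}^\dagger\beta_{j'}^\dagger]=\delta_{ll'}\beta_j\beta_{j'}^\dagger-\delta_{jj'}\gamma_{l'}^\dagger\gamma_l .$$
The first term yields $\sum Z_lZ_l^\dagger$. The second yields $\sum W_j^\dagger W_j$ minus a positive quadratic operator. Thus
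$$\{T,T^\dagger\}\le\sum_iY_i^\dagger Y_i+\sum_jW_j^\dagger W_j+\sum_lZ_lZ_l^\dagger .\tag{B1}$$
Only the anticommutation relations were used, so each leg may be of either kind.

Let $T(x)$ be a normal-ordered product of three fields with top scale $\Delta$, and put $T(g)=\sum_xg(x)T(x)$. By Parseval's identity, each sum in (B1) has expectation at most $\sum_x|g(x)|^2\|M(x)\psi\|^2$. Here $M$ is $\beta\gamma$, $\alpha^\dagger\gamma$ or $\beta^\dagger\alpha$. Therefore
$$\|T(g)\|\lesssim\Delta\|g\|_2 .\tag{B2}$$

Call $T$ *admissible* if $T$ or $T^\dagger$ can be arranged as $\alpha^\dagger\beta\gamma$, with $\alpha,\gamma$ annihilators and $\Delta_\beta\lesssim\Delta_\alpha\lesssim\Delta_\gamma$. This includes, after renaming, the case where all scales are $\lesssim U$. For admissible $T$, each of the three pairs $M$ ends with an annihilator of its top scale, up to a constant. Then (3) gives $\|M\psi\|\lesssim U$, and
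$$\|T(g)\psi\|\lesssim U\|g\|_2\qquad(T\text{ admissible},\ \psi\text{ cold}).\tag{B3}$$

### 3. Proof of Lemma 1

The anticommutator of two fields is a function $g(x-y)$. It vanishes unless the fields share a band, of scale $\Delta$ say. It obeys $|\hat g|\le1$, $\|g\|_2^2\lesssim\Delta$ and $\|g\|_\infty\lesssim\Delta$.

*Norm bounds.* The commutator of $\varphi$ with $\sum_yO(y)$ is a sum of terms $T(g)$, with $\|g\|_2\lesssim\Delta_\varphi^{1/2}$ for a field and $\|g\|_2\le1$ for $a_k$. So (B2) and (5) bound the first two terms of (7).

For the third term, note that $\mathcal U$ is diagonal in the site occupations, and that each $c_x$ or $c^\dagger_x$ changes its eigenvalue by at most one. If $P$ is cubic, the function $\theta\mapsto e^{i\theta\mathcal U}Pe^{-i\theta\mathcal U}$ thus has frequencies in $[-3,3]$ and constant norm. Bernstein's inequality for band-limited functions gives
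$$\|[P,\mathcal U]\|\le3\|P\|,\tag{B4}$$
which completes the proof of (7).

*Single modes.* If $|\xi_k|\le U$, removing $a_k^\dagger$ from a balanced monomial leaves an admissible triple. Then (B3) and (7) give $\|R(a_k)\psi\|\lessapprox U^2$.

*Proof of (8).* By (7), all terms with two or more factors of $U$ satisfy (8) in operator norm. The remaining term is $U[\varphi_1,\mathcal U_b]\varphi_2\cdots\varphi_n\psi$. Move the commutator to the right. In each resulting term, $r\ge1$ of the $\varphi_i$ are contracted with creators of a balanced monomial of top scale $\Delta$. The uncontracted $\varphi_i$ stand on the left and are bounded by their norms.

The surviving legs of the monomial include its top annihilator, unless the monomial is low. Their action on $\psi$ is therefore $\lesssim\Delta^{(4-r)/2}U/\Delta$. For $r\ge2$, the product of the contractions has $\ell^1$ norm $\lesssim\Delta^{(r-2)/2}\prod\Delta_{\varphi_i}^{1/2}$, the product running over the contracted fields. Multiplying the two bounds gives $U\prod\Delta_{\varphi_i}^{1/2}$, as required.

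For $r=1$ we have a term $T(g)\psi$. If $\Delta_{\varphi_1}\ge\Delta/8$, translation invariance gives
$$\|T(g)\psi\|\le\|\hat g\|_\infty\|T(0)\psi\|\lesssim U\Delta^{1/2}\lesssim U\Delta_{\varphi_1}^{1/2}.$$
Otherwise $T$ still contains the top creator and the top annihilator. It is then admissible, and (B3) gives the same bound.

*Proof of (9).* By (5), the expression is a superposition of terms $\langle\varphi_0^\dagger(x)[T(x),\mathcal U]\rangle$. Here $\varphi_0^\dagger$ is a creator in the given band, and $T$ consists of the other three legs of an unbalanced monomial. If that monomial has top scale $\Delta_u$, its total weight is $\lesssim1/\Delta_u$.

Normal order $[T(x),\mathcal U]$ by Wick's theorem, with $r=1,2$ or $3$ contractions. Multiplying by $\varphi_0^\dagger$ on the left preserves normal order. Let $\Delta'$ be the largest scale among the uncontracted legs other than $\varphi_0^\dagger$.

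- For $r=1$, separate the legs. Apply the Cauchy–Schwarz inequality between the triple at $x$ and the triple at $y$, using $|\hat g|\le1$. Order them so that the leg of scale $\Delta'$ acts on the state. The result is $\lesssim\Delta^{1/2}\,\Delta_u\,\Delta'^{3/2}\,U/\Delta'$.
- For $r=2$, the product of the two contractions has $\ell^1$ norm $\lesssim\Delta_u$. The four legs give $\Delta^{1/2}\Delta'^{3/2}U/\Delta'$, so the same bound holds.
- The terms with $r=3$ add up to the linear part of $[[a_k,S],\mathcal U]$. By conservation of momentum and of both particle numbers, this part is $\sigma_ka_k$. The number $\sigma_k$ is real, because $S$ and $\mathcal U$ have real coefficients in momentum space. These terms have no imaginary part.

Since $\Delta'\lesssim1$, dividing by $\Delta_u$ and summing over monomials proves (9). ∎

## Appendix C: Averages over the free motion

Choose $c_0$ so small that, on $|\xi_k|\le c_0$, we have $\nabla\xi\ne0$ and $|k_i|\le k_1<\pi/2$ for some $k_1$. This is possible because $-6<\mu<-4$. All legs in this appendix lie in that region.

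Momentum sums are bounded by integrals after enlarging each interval by $O(V^{-1/3})$. This is harmless, since all the resolutions used are $\gtrsim U^{3/2}$.

### 1. Phase space of a pair of legs

A pair of legs with momenta $k,p$ is a *Cooper pair* if both are of type $c$ or both of type $c^\dagger$. It then carries momentum $Q=\pm(k+p)$ and frequency $\pm(\xi_k+\xi_p)$. Otherwise it carries momentum $\pm(k-p)$ and frequency $\pm(\xi_k-\xi_p)$. Since $\xi$ is even, $|\xi_k-\xi_p|\lesssim|Q|$ in both cases.

Let $\rho_Q$ be the largest number per site of pairs with momentum $Q$ and frequency in an interval of length $\eta$. Suppose one leg is confined to at most two energy intervals of total width $\lesssim d$, where $d\ge\eta$. Then
$$\rho_Q\lesssim d\,\eta/|Q|,\qquad\text{and also }\rho_Q\lesssim\eta\text{ for a Cooper pair}.\tag{C1}$$

To prove this, write the two momenta as $q\pm Q/2$, reversing one of them for a Cooper pair. Put $u_i=\sin q_i$; the Jacobian is bounded. The difference and the sum of the two energies are
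$$4\sum_iu_i\sin\frac{Q_i}2,\qquad -4\sum_i\cos\frac{Q_i}{2}\,\sqrt{1-u_i^2}-2\mu .$$
The first is linear in $u$, with gradient $\asymp|Q|$. The second is uniformly convex on the cube $|u_i|\le\sin k_1$.

On any plane section of this cube, the radial derivative of the sum at distance $r$ from its minimum is $\gtrsim r$. So the area on which the sum lies in an interval of length $\eta$ is $\lesssim\eta$. Integrating over parallel planes gives the Cooper bound. It also shows that confining both the sum and the difference to such intervals leaves a volume $\lesssim\eta^2/|Q|$. Covering the width $d$ by $O(d/\eta)$ intervals gives the first bound.

### 2. Marking one leg

Separate the four legs of a monomial and mark one of them, $\varphi$. Suppose its levels hold at most $n$ excitations per site and the other three legs are admissible. Write $\langle\overline O_\eta\rangle=V^{-1}\sum_k\langle\varphi_kT_k\rangle$, with $T_k$ including the time average. Letting $\varphi_k$ act as an annihilator on the bra or on the ket gives
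$$|\langle\overline O_\eta\rangle|^2\le n\,\frac1V\sum_k\langle\{T_k,T_k^\dagger\}\rangle .\tag{C2}$$

Each of the three terms of (B1) removes a second leg, of momentum $p$, and leaves a pair $M$. Let $M_Q(s)=V^{-1/2}\sum_xe^{iQx}M_s(x)$, and put
$$X_Q=\eta\int_0^{1/\eta}\|M_Q(s)\psi\|^2ds .$$
Let $Q$ and $\omega$ be the momentum and frequency of the removed pair, with the appropriate signs. The contribution of this term to the sum in (C2) is at most
$$\frac1{V^2}\sum_{k,p}\Big\|\eta\int_0^{1/\eta}e^{i\omega s}M_Q(s)\psi\,ds\Big\|^2\lesssim\frac1V\sum_Q\rho_QX_Q ,\tag{C3}$$
where $\rho_Q$ refers to the removed pair.

This is the large sieve inequality [16]. To check it, call the vector in (C3) $\Phi(\omega)$. On an interval $I$ of length $\eta$,
$$\sup_I\|\Phi\|^2\lesssim\eta^{-1}\int_I\|\Phi\|^2+\eta\int_I\|\Phi'\|^2 .$$
Summing over adjacent intervals and using Plancherel's theorem gives (C3).

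For a set $\mathcal Q$ of momenta, write $X(\mathcal Q)=V^{-1}\sum_{Q\in\mathcal Q}X_Q$. By (3),
$$X(\mathcal Q)\lesssim U^2 .\tag{C4}$$

### 3. Long-wavelength fluctuations of a pair

Let $M=\beta\gamma$, where $\gamma$ is an annihilator and $\Delta_\beta\lesssim\Delta_\gamma$. Let $\mathcal Q\subset\{|Q|\le\lambda\}$ with $\eta\lesssim\lambda\lesssim1$. Let $\rho$ be the maximum over $\mathcal Q$ of $\rho_Q$ for the pair $M$ itself. We claim that
$$X(\mathcal Q)\lesssim U^2\big(\rho/\Delta_\beta+\lambda\big).\tag{C5}$$

Let $X^{\sup}$ be the supremum of $X(\mathcal Q)$ over cold states, with a fixed coldness constant and any number of additional species. It is finite. We use the fact that a ball of radius $\lambda$ contains $\lesssim\Delta_\beta\lambda^2V$ levels of the band of $\beta$.

Normal order $M_Q^\dagger M_Q$. A contraction occurs only if $\beta$ is a creator, and it contributes $\lesssim(U^2/\Delta_\gamma)\Delta_\beta\lambda^2\lesssim U^2\lambda^2$.

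The rest is a time-averaged quartic term with the restriction $Q\in\mathcal Q$. Separate its legs and mark the leg $\beta$ coming from $M_Q$, so that $n\lesssim U^2/\Delta_\beta$. The remaining triple $\gamma^\dagger\beta^\dagger\gamma$ is admissible. Apply (C2) and (B1).

- Removing $\gamma$ leaves a copy of $M$ in the enlarged cold state. By (C3) this contributes $\lesssim\rho X^{\sup}$.
- In the other two terms $\gamma$ survives and acts on the state. At fixed marked momentum $k$, the restriction $Q\in\mathcal Q$ confines $\gamma$ to a ball of radius $\lambda$ around $\pm k$. Use the triangle inequality in $s$ and Parseval's identity in the removed momentum. Each term is then $\lesssim\Delta_\gamma$ times the density of $\gamma$ excitations in that ball. Summing over $k$ gives $\Delta_\gamma\cdot\Delta_\beta\lambda^2\cdot U^2/\Delta_\gamma=U^2\Delta_\beta\lambda^2$.

Altogether,
$$X^{\sup}\lesssim U^2\lambda^2+\Big[\frac{U^2}{\Delta_\beta}\big(\rho X^{\sup}+U^2\Delta_\beta\lambda^2\big)\Big]^{1/2},$$
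which implies (C5). Inserting (C1), and using $\Delta_\beta\ge U$, we obtain
$$X(|Q|\asymp\lambda)\lesssim U^2\Big(\frac\eta\lambda+\lambda\Big),\qquad X(|Q|\le\lambda)\lesssim U^2\Big(\frac\eta U+\lambda\Big)\ \text{ for a Cooper pair}.\tag{C6}$$

### 4. Proof of Lemma 2

Call two legs *twins* if they lie in the same band and one is of type $c$, the other of type $c^\dagger$. Twins always consist of a creator and an annihilator. A monomial that is not diagonal has a leg with no twin.

We mark a twinless leg so that the remaining triple is admissible.

- If the monomial is low, mark any twinless leg.
- If $\Delta_2\ge64\Delta_3$, mark leg 3, which is twinless. Otherwise, mark a twinless middle leg if there is one. In both cases legs 1 and 4 remain, so the triple is admissible.
- If both middle legs have twins, mark a twinless outer leg, say leg 1. Legs 2 and 3 are then twins of each other, or both are twins of leg 4. Either way the triple is admissible.

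Split the band of the marked leg into $O(\ln(1/U))$ layers, according to the distance of $\xi_k$ from the ends of the band. The innermost layer has distance at most $d=\eta$. The others have distance in $(d/2,d]$, with $d=2\eta,4\eta,\dots$ Since $d\lesssim\Delta_\varphi$, a layer holds
$$n\lesssim\min(d,\,U^2/d)\le U$$
excitations per site. By (C2) and (C3), it suffices to bound $nV^{-1}\sum_Q\rho_QX_Q$ for each layer and each of the three removed pairs. Let $c$ be a small constant.

*Momenta $|Q|\asymp\lambda\ge cd$.* By (C1) and (C6), each such dyadic range contributes at most a constant times
$$n\,\frac{d\eta}\lambda\,U^2\Big(\frac\eta\lambda+\lambda\Big)\lesssim U^2\min(d^2,U^2)\,\frac{\eta^2}{\lambda^2}+U^4\eta .\tag{C7}$$
This is always $\lesssim U^2\eta^2+U^4\eta$.

If $\Delta_2\ge64\Delta_3$, the energy of every other leg differs from that of the marked leg by $\gtrsim\Delta_2$. Then only $\lambda\gtrsim\Delta_2$ occurs, and (C7) is $\lesssim U^4\eta^2/\Delta_2^2+U^4\eta$. No smaller momenta arise in this case.

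*Momenta $|Q|<cd$, removed pair not Cooper.* The marked leg is twinless, so its partner lies in another band. Outside the innermost layer this forces $|Q|\gtrsim d$, and there is no contribution. In the innermost layer, $n\lesssim\eta$ and $\rho_Q\lesssim\eta$. By (C4) the contribution is $\lesssim U^2\eta^2$.

*Momenta $|Q|<cd$, removed pair Cooper.* The remaining pair $M$ is then also a Cooper pair. By (C1) and (C6) the contribution is
$$\lesssim n\,\eta\,U^2(\eta/U+d)\lesssim U^2\eta^2+U^4\eta .$$

There are only logarithmically many layers and dyadic ranges. Taking square roots and summing gives (11). ∎
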